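\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
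\newcommand{\trop}{\operatorname{trop}}
\newcommand{\tors}{{\textup{tors}}}

\begin{document}

\title[Canonical Heights and the Faltings Height]
{A Lower Bound for the Canonical Height on Abelian Varieties
in Terms of the Faltings Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a principally polarized abelian variety of dimension~$g$
over a number field~$K$, and let $h\ge1$ be an upper bound for its
Faltings height. We show that every nontorsion point of~$A(K)$ has
canonical height at least $ch^{-g-1}$, and that~$A(K)$ has at most
$c^{-1}h^{g/2}$ torsion points, where $c>0$ depends only on~$g$ and
$[K:\QQ]$. For $g\ge2$ this improves the exponents~$2g$ and~$g$ of
Gaudron and R\'emond~\cite{GRpetits}.
\end{abstract}

\maketitle

\section{Introduction}
The Lang--Silverman conjecture~\cite{Lang,SilvermanConj} concerns a
polarized abelian variety~$A$ of dimension~$g$ over a number field~$K$
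and a point $P\in A(K)$ whose multiples are Zariski dense. It predicts
that $\hhat(P)\ge c\max\{1,h_F(A)\}$, where~$h_F$ is the stable
Faltings height and $c>0$ depends only on~$g$ and~$K$. Its companion,
the torsion conjecture, predicts that $\#A(K)_\tors$ is bounded in
terms of~$g$ and~$K$. The estimates known for all~$A$ are much weaker.
They go back to Masser~\cite{MasserFamilies} and David~\cite{David},
and they lose a power of~$h_F(A)$. The best exponents, due to Gaudron
and R\'emond~\cite{GRpetits}, are~$2g$ for the height and~$g$ for the
torsion. In this paper we replace them by~$g+1$ and~$g/2$.

Let~$L$ be a symmetric ample line bundle on~$A/K$, let $\deg A=(L^g)$,
let~$\hhat$ be the canonical height attached to~$L$, and put
$$
  H=\max\{1,\,h_F(A),\,\log\deg A\}.
$$

\begin{theorem}
\label{theorem:main}
There is a constant $c>0$, depending only on~$g$ and $[K:\QQ]$, with
the following properties.
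\begin{enumerate}
\item[\upshape(a)]
Every nontorsion point $P\in A(K)$ satisfies
$$
  \hhat(P)\ge \frac{c}{(\deg A)^2\,H^{g+1}}.
$$
\item[\upshape(b)]
If $\ZZ P$ is Zariski dense in~$A$, then the exponent $g+1$ may be
lowered to $g+\frac{g+1}{4g+1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{theorem:torsion}
There is a constant $c'$, depending only on~$g$ and $[K:\QQ]$, such that
$$
  \#A(K)_\tors\le c'\,(\deg A)\,H^{g/2}.
$$
\end{theorem}

\begin{remark}
Twice a principal polarization is induced by a symmetric line bundle
over~$K$ of degree~$2^gg!$, so the statements in the abstract follow.
We do not prove either conjecture, and both remain open. The gain is in
the dependence on~$h_F(A)$. Our constants come from counting points
over a residue field of~$K$, so their dependence on $[K:\QQ]$ is
exponential, whereas in~\cite{GRpetits} it is polynomial.
\end{remark}

The proof takes place at a single place~$v$ of~$K$ above~$2$. We
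measure the degeneration of~$A$ at~$v$ by a number~$T$, and we prove
two estimates, one that improves as~$T$ grows and one that improves
as~$T$ shrinks. If~$T$ is large, then many theta functions are very
small at~$v$ on a positive proportion of the multiples of~$P$, and
about $(H/T)^g$ multiples suffice to bound the height. If~$T$ is small,
then an integer of size at most about~$T^g$ moves~$P$ into the formal
group. The multiples of the new point lie on a $2$-adic analytic curve,
and about~$H$ of them suffice, whatever the dimension. The two
estimates meet near $T=\sqrt H$.

Section~\ref{section:history} reviews earlier work.
Section~\ref{section:preliminaries} contains notation, the results that
we quote from Arakelov theory, and a zero estimate.
Section~\ref{section:determinants} turns a $v$-adic upper bound for a
determinant into a lower bound for a height. The two estimates are
proved in Sections~\ref{section:deep} and~\ref{section:shallow}, and
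they are combined in Section~\ref{section:proof}.
Section~\ref{section:torsion} treats torsion points.

\section{Earlier Results on the Lang--Silverman Conjecture}
\label{section:history}

\subsection{Elliptic Curves}
Silverman~\cite{SilvermanDuke} proved Lang's conjecture for curves with
integral $j$-invariant. Hindry and Silverman~\cite{HindrySilverman}
proved it with a constant depending on the Szpiro ratio, and
Petsche~\cite{Petsche} made this dependence polynomial. The torsion
conjecture for $g=1$ is Merel's theorem~\cite{Merel}. We claim nothing
new in dimension one.

\subsection{Abelian Varieties over Number Fields}
Masser~\cite{MasserFamilies} obtained lower bounds that are polynomial
in the height of~$A$ as~$A$ varies in a family. David~\cite{David} gave
a bound that improves when an archimedean period matrix is large, which
yields the conjecture for certain families; see
also~\cite{MasserLarge}, and~\cite{Pazuki} for abelian surfaces. Bosser
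and Gaudron~\cite{BosserGaudron} gave a fully explicit bound. Writing
$D=[K:\QQ]$, Gaudron and R\'emond~\cite{GRpetits} proved that
$$
  \hhat(P)\ge D^{-1}\bigl((6g)^8D\max\{1,h_F(A),\log D\}\bigr)^{-2g}
$$
for every nontorsion $P\in A(K)$ and every polarization. For fixed~$D$
and $\deg A$, their bound for the number of torsion points has
order~$H^g$. Table~\ref{table:history} compares the height bounds
when~$g$, $D$ and $\deg A$ are fixed.

\begin{table}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|} \hline
$\hhat(P)\ge{}$ & Condition on $P$ & Reference \\ \hline\hline
$cH^{-4g-1-\epsilon}$ & $\ZZ P$ dense & David (1993) \cite{David} \\ \hline
$cH^{-10^5g}$ & nontorsion & Bosser--Gaudron (2019) \cite{BosserGaudron} \\ \hline
$cH^{-2g}$ & nontorsion & Gaudron--R\'emond (2025) \cite{GRpetits} \\ \hline
$cH^{-g-1}$ & nontorsion & Theorem~\ref{theorem:main}(a) \\ \hline
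$cH^{-g-(g+1)/(4g+1)}$ & $\ZZ P$ dense & Theorem~\ref{theorem:main}(b) \\ \hline
\end{tabular}
\smallskip
\caption{Lower bounds for $\hhat$ in terms of the Faltings height}
\label{table:history}
\end{center}
\end{table}

\subsection{Abelian Varieties over Function Fields}
In characteristic zero, the function field analogs of the two
conjectures are the subject of recent work of Looper and
Yap~\cite{LooperYap} and of Gao and Gu~\cite{GaoGu}. An inequality of
Szpiro type is available in that setting, but not over number fields.

\subsection{Sources of the Method}
The pigeonhole argument on the components of a bad fiber is that of
Hindry and Silverman~\cite{HindrySilverman}. Looper and
Yap~\cite{LooperYap} use the smallness of determinants of sections at
bad places in higher dimension, and the way in which~$T$ enters
Section~\ref{section:deep} parallels the role of the period matrix
in~\cite{David,GRpetits}. Moving a point into the formal group at one
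fixed prime is a known source of height inequalities, see for
instance~\cite{SilvermanAb}, and of bounds for
torsion~\cite{ClarkXarles}. Section~\ref{section:shallow} is
Schneider's method on a $p$-adic one-parameter subgroup
(cf.~\cite{Bertrand}), carried out with Laurent's interpolation
determinants~\cite{Laurent} and Fel'dman's binomial polynomials
(see~\cite{Waldschmidt}). The improvement of the exponents comes from
playing the two estimates against each other at the same place.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Notation}
Replacing~$K$ by $K(A[12])$ multiplies its degree by at most a function
of~$g$ and changes neither~$H$ nor~$\hhat$. Over this field~$A$ is
semistable, by Raynaud's criterion, and all of its endomorphisms are
rational~\cite{Silverberg}. We may therefore assume throughout that
\emph{every abelian subvariety of~$A_{\Kbar}$ is defined over~$K$ and is
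semistable}. We use the following notation.

\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\labelsep}{1em}
  \setlength{\leftmargin}{5em}\setlength{\itemsep}{2pt}}
\item[$d,\ \eta$]
$d=[K:\QQ]$ and $\eta=(\log2)/d$.
\item[$v$]
a fixed place of~$K$ above~$2$, with valuation ring~$O_v$,
uniformizer~$\varpi$, and residue field of order $q\le2^d$. We fix an
embedding $\Kbar\subset\Kbar_v$ and normalize $|2|_v=1/2$ and
$\ord(\varpi)=1$.
\item[$B$]
an abelian subvariety of~$A$, of dimension~$b$. It is nonzero unless we
say otherwise. We write~$L$ also for $L|_B$.
\item[$B'$]
an abelian subvariety of~$B$, possibly zero, of dimension~$b'$.
\item[$\deg B$]
the intersection number $(L^b\cdot B)$. The zero subvariety has
degree~$1$.
\item[$H(B)$]
$\max\{1,h_F(B),\log\deg B\}$, so that $H=H(A)$.
\item[$c,\ c_i$]
positive constants depending only on~$g$ and~$d$. The unnumbered
constant~$c$ may change from line to line.
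\end{list}

\begin{remark}
\label{remark:weights}
For a place~$w$ of a finite extension~$K'/K$, we let $|\cdot|_w$ extend
the usual absolute value on~$\QQ$ and put $d_w=[K'_w:\QQ_w]/[K':\QQ]$.
Then
$$
  \sum_{w|v}d_w\log|\varpi|_w=-\frac{\log q}{d}\le-\eta.
$$
\end{remark}

\subsection{Canonical Metrics and the Faltings Height}
Rigidify~$L$ at the origin. At each place~$w$ there is a unique bounded
continuous metric $\|\cdot\|_w$ on~$L$ for which $[2]^*L\cong L^4$ is
an isometry. These canonical metrics are compatible with tensor powers
and with restriction to abelian subvarieties. For $x\in A(K')$ and any
nonzero vector~$\ell$ in the fiber of~$L$ at~$x$ we have
\begin{equation}
  \label{equation:localglobal}
  \hhat(x)=-\sum_w d_w\log\|\ell\|_w.
\end{equation}
If~$L^n$ extends to a cubical line bundle on a semiabelian model
at a finite place, then the metric that the extension defines at
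integral points of the model is the canonical one. Such an extension
always exists on the identity component of the N\'eron model.
See~\cite[Chapters~II and~III]{MoretBailly}. For a section~$s$ of~$L^n$
on~$B$ defined over~$\Kbar_v$, we put
$$
  \|s\|_{\sup}=\sup_{x\in B(\Kbar_v)}\|s(x)\|_v.
$$

\begin{theorem}
\label{theorem:arakelov}
Let $n\ge1$ and $N=h^0(B,L^n)=n^b\deg B/b!$.
\begin{enumerate}
\item[\upshape(a)]
\textup{(Moret-Bailly, Bost)}
Let $F\subset B(\Kbar)$ be finite. There are a finite extension $K'/K$,
a semiabelian model~$\Bcal$ of~$B$ over~$O_{K'}$ to which the points
of~$F$ extend, and a cubical extension~$\Mcal$ of~$L^n$ to~$\Bcal$, such
that $\Ecal=H^0(\Bcal,\Mcal)$ is locally free of rank~$N$ and
$$
  \hat\mu(\Ecal):=\frac{\widehat{\deg}\,\Ecal}{N[K':\QQ]}
  =-\frac12h_F(B)+\frac14\log N+O(b).
$$
Here~$\Ecal$ carries the $L^2$ norms for the Haar probability measures,
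and the implied constant is absolute.
\item[\upshape(b)]
\textup{(Matrix lemma)}
For an archimedean place~$w$, let~$\rho_w$ be the length of a shortest
nonzero period of~$B$ for the Riemann form of~$L$. Then
$\sum_{w|\infty}d_w\rho_w^{-2}\le cH(B)$.
\item[\upshape(c)]
Every abelian variety of dimension at most~$g$ has $h_F\ge-c$.
\end{enumerate}
\end{theorem}
\begin{proof}
For~(a), see \cite[Theorem~4.10]{Bost}, or the account
in~\cite[\S4]{Gaudron}. Part~(b) goes back to Masser; this form is
in~\cite[\S1]{GRperiodes}. Part~(c) is Bost's inequality~\cite{Bost},
see also the appendix to~\cite{GRperiodes}.
\end{proof}

\begin{lemma}
\label{lemma:subvariety}
If $0\ne B'\subset B$, then $H(B')\le c\bigl(H(B)+\log\deg B'\bigr)$.
\end{lemma}
\begin{proof}
Let~$B''$ be the complement of~$B'$ in~$B$ determined by~$L$. The group
$B'\cap B''$ lies in the kernel of the polarization of~$B'$, so the
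isogeny $B'\times B''\to B$ has degree at most $(\deg B')^2$. An
isogeny changes~$h_F$ by at most half the logarithm of its degree. Thus
$h_F(B')+h_F(B'')\le h_F(B)+\log\deg B'$, and we apply
Theorem~\ref{theorem:arakelov}(c) to~$B''$.
\end{proof}

\subsection{A Zero Estimate}
We need Philippon's zero estimate~\cite{Philippon} without
multiplicities. We include the standard proof, because it matters here
that no constant depends on a projective embedding.

Let~$G$ be~$B$ or $\GG_a\times B$, and let~$\bar G$ be~$B$ or
$\PP^1\times B$, respectively. Let~$M$ be an ample line bundle
on~$\bar G$. For an irreducible closed subset $Z\subset G$ we put
$\deg_MZ=(M^{\dim Z}\cdot\bar Z)$. For $\Sigma\subset G(\Kbar)$, we
write~$\Sigma(j)$ for the set of sums of~$j$ elements of~$\Sigma$.

\begin{lemma}
\label{lemma:zero}
Let $e=\dim G$, and let $\Sigma\subset G(\Kbar)$ be a finite set
containing~$0$. If a nonzero section of~$M$ vanishes on~$\Sigma(e)$,
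then there is a connected algebraic subgroup $G'\ne G$ with
$$
  \#\bigl((\Sigma+G')/G'\bigr)\cdot\deg_MG'\le\deg_MG.
$$
\end{lemma}
\begin{proof}
Let $Z_0\subset G$ be the zero set of the section. Translations extend
to~$\bar G$ and preserve the numerical class of~$M$. Hence cutting an
irreducible set by a translate of~$Z_0$ either leaves it unchanged or
replaces it by components of no greater total degree. By induction, the
irreducible components of any intersection of translates of~$Z_0$ have
total degree at most~$\deg_MG$.

For $1\le j\le e$ let $Z_j=\bigcap_{\sigma\in\Sigma(j)}(Z_0-\sigma)$.
The sets $Z_0\supset\dots\supset Z_e$ contain~$0$ and have dimension
less than~$e$, so $\dim Z_j=\dim Z_{j+1}$ for some $j<e$. Let~$V$ be a
component of~$Z_{j+1}$ of maximal dimension, and let
$$
  Z=\{x\in G:V+x\subset Z_j\}=\bigcap_{y\in V}(Z_j-y).
$$
Then $\Sigma\subset Z$. For $x\in Z$, the set $V+x$ is one of the
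finitely many components of~$Z_j$. So~$Z$ is a finite union of cosets
of the identity component~$G'$ of the stabilizer of~$V$, and
$\dim G'\le\dim V<e$. Since~$Z$ is an intersection of translates
of~$Z_0$, these cosets have total degree at most $\deg_MG$.
\end{proof}

\section{Interpolation Determinants}
\label{section:determinants}
Both of our estimates come from one application of the product formula.
Fix integers $n\ge1$ and $J\ge0$, and put
$$
  N=h^0(B,L^n),\qquad R=(J+1)N.
$$
Let $k_1,\dots,k_R$ be nonnegative integers and let
$x_1,\dots,x_R\in B(K)$. To an $N$-tuple $\bfs=(s_1,\dots,s_N)$ of
sections of~$L^n$ on~$B$ we attach
$$
  \Delta(\bfs)=\det\left(\binom{k_i}{l}s_j(x_i)\right)
  \in\bigotimes_{i=1}^R L^n_{x_i}.
$$
The rows are indexed by~$i$, and the columns by the pairs $(l,j)$ with
$0\le l\le J$ and $1\le j\le N$. If $J=0$, this is simply
$\det(s_j(x_i))$. Let $\Lambda\ge1$ be an upper bound for the binomial
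coefficients that occur.

\begin{proposition}
\label{proposition:determinant}
Suppose that~$\Delta$ is nonzero on a basis of $H^0(B,L^n)$. Let
$\gamma\ge0$ be such that
$$
  \|\Delta(\bfs)\|_v\le|\varpi|_v^{\gamma R}
$$
whenever the~$s_j$ are defined over~$\Kbar_v$ and satisfy
$\|s_j\|_{\sup}\le1$. Then
$$
  \eta\gamma\le n\max_i\hhat(x_i)+\log\Lambda+\log(J+1)
   +c_1\bigl(H(B)+\log n\bigr).
$$
\end{proposition}
\begin{proof}
Fix a $K$-basis~$\bfs^0$ of $H^0(B,L^n)$. Since $B(\Kbar)$ is dense in
$B(\Kbar_v)$, there are points $y_1,\dots,y_N\in B(\Kbar)$ at which
$\|\det(s^0_j(y_i))\|_v$ is at least half of its supremum over
$B(\Kbar_v)^N$. Cramer's rule then gives
\begin{equation}
  \label{equation:norming}
  \|s\|_{\sup}\le2\max_i\|s(y_i)\|_v
\end{equation}
for every section~$s$. We apply Theorem~\ref{theorem:arakelov}(a),
taking for~$F$ the~$x_i$ together with all $K$-conjugates of the~$y_i$.

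For each place~$w$ of~$K'$, let~$\bfs^w$ be a basis of
$\Ecal\otimes O_w$ if~$w$ is finite, and an orthonormal basis if~$w$ is
archimedean. A change of basis with determinant~$\delta$
multiplies~$\Delta$ by~$\delta^{J+1}$. Comparing each~$\bfs^w$
with~$\bfs^0$ and using~\eqref{equation:localglobal}, we obtain
\begin{equation}
  \label{equation:product}
  \sum_wd_w\log\|\Delta(\bfs^w)\|_w
  =R\,\hat\mu(\Ecal)-n\sum_{i=1}^R\hhat(x_i).
\end{equation}
We bound the terms on the left.

If~$w$ is finite, then every entry of the matrix has norm at most~$1$,
so $\|\Delta(\bfs^w)\|_w\le1$. If moreover $w|v$, then under a
corresponding embedding $K'\to\Kbar_v$ the image of~$F$ contains
the~$y_i$. By~\eqref{equation:norming}, the hypothesis applies
to~$2\bfs^w$, and so
$$
  \|\Delta(\bfs^w)\|_w\le2^R|\varpi|_w^{\gamma R}.
$$

Let~$w$ be archimedean, let~$s$ have $L^2$ norm~$1$, and let~$x$ be a
complex point of~$B$. Give the tangent space the norm $|\cdot|$ defined
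by the Riemann form of~$L^n$. Then the period lattice has covolume~$N$,
and $\|s(x+\exp z)\|_w=|f(z)|e^{-\pi|z|^2/2}$ with~$f$ holomorphic. The
open ball of radius $r_w=\min\{1,\rho_w/2\}$ injects into~$B$, so the
mean value inequality for~$|f|^2$ gives
$\|s(x)\|_w^2\le cNr_w^{-2b}$. Hadamard's inequality now yields
$$
  \frac1R\log\|\Delta(\bfs^w)\|_w
  \le\log\Lambda+\log(J+1)+\log N+c\,(1+\rho_w^{-2}).
$$

Insert these bounds into~\eqref{equation:product} and divide by~$R$.
The proposition follows from Remark~\ref{remark:weights},
Theorem~\ref{theorem:arakelov}(a,b), and the inequality
$\log N\le b\log n+H(B)$.
\end{proof}

\section{The Case of Deep Degeneration}
\label{section:deep}
We now define the number~$T$ and show that when it is large, any large
set of small rational points is concentrated on a coset of a proper
abelian subvariety.

\subsection{Uniformization}
Let~$r$ be the toric rank of the reduction of~$B$ at~$v$, and suppose
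that $r\ge1$. The following facts are due to Raynaud, Faltings--Chai
and Bosch--L\"utkebohmert. See \cite{BoschLutkebohmert},
\cite[Chapters~II and~III]{FaltingsChai}, and~\cite{FRSS}; for the
canonical metric see also~\cite{deJongShokrieh}.

\begin{theorem}
\label{theorem:uniformization}
Over a finite unramified extension of~$K_v$ there are an extension~$E$
of an abelian variety~$B_0$ with good reduction by a split torus~$\TT$
of dimension~$r$, and a surjective analytic homomorphism $\pr:E\to B$
whose kernel~$Y$ is free of rank~$r$. Let~$X$ be the character group
of~$\TT$ and let $W=\Hom(X,\RR)$. The following hold over~$\Kbar_v$.
\begin{enumerate}
\item[\upshape(a)]
There is a homomorphism $\trop:E(\Kbar_v)\to W$ such that
$\langle u,\trop t\rangle=\ord u(t)$ for $u\in X$ and $t\in\TT$. It
identifies~$Y$ with a subgroup of finite index in $\Hom(X,\ZZ)$. The
quotient is the geometric component group~$\Phi$ of the N\'eron model
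of~$B$ over~$O_v$.
\item[\upshape(b)]
The bundle $\pr^*L$ is the pullback of an ample line bundle~$L_0$
on~$B_0$. Attached to~$L$ is an injection $\lambda:Y\to X$ for which
$(y,y')=\langle\lambda y,y'\rangle$ extends to an inner product on~$W$.
\item[\upshape(c)]
Let $\|\cdot\|_0$ be the metric on $\pr^*L$ that comes from the good
reduction of $(B_0,L_0)$. Then
$\|\cdot\|_v=|\varpi|_v^{\kappa\circ\trop}\|\cdot\|_0$, where
$\kappa(z)=\frac12|z+\beta|^2+\textup{constant}$ for some $\beta\in W$.
\item[\upshape(d)]
The pullback of a section~$s$ of~$L^n$ has a convergent Fourier
expansion $\sum_{u\in X}s_u$, where $s_u(tx)=u(t)s_u(x)$ for
$t\in\TT$, and
$$
  \|s_u(x)\|_0\le\sup_{\trop t=0}\|s(tx)\|_0.
$$
For each class $a\in X/n\lambda Y$, the partial sum $\sum_{u\in a}s_u$
descends to a section of~$L^n$. This gives a decomposition
$H^0(B,L^n)\otimes\Kbar_v=\bigoplus_aV_a$ in which every~$V_a$ has
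dimension $h^0(B_0,L_0^n)$.
\end{enumerate}
\end{theorem}

For $u\in X$ define $u^\sharp\in W$ by $(u^\sharp,z)=\langle u,z\rangle$,
so that $(\lambda y)^\sharp=y$. Let $Y^\vee\subset W$ be the lattice
dual to~$Y$.

\begin{definition}
Let~$\xi$ be a shortest nonzero vector of~$Y^\vee$. The \emph{depth}
of~$B$ at~$v$ is $T(B)=|\xi|^{-2}$. We also define a homomorphism
$$
  \tau:B(\Kbar_v)\longrightarrow\RR/\ZZ,\qquad
  \tau(\pr x)=(\xi,\trop x).
$$
If~$B$ has good reduction at~$v$, we put $T(B)=0$.
\end{definition}

For a Tate curve with $L$ of degree one, $T(B)$ is the valuation of
the Tate parameter.

\begin{lemma}
\label{lemma:components}
We have $\#\Phi\le\bigl(b\max\{1,T(B)\}\bigr)^b$.
\end{lemma}
\begin{proof}
We may assume that $r\ge1$. Since $\lambda Y\subset X$, we have
$\Hom(X,\ZZ)\subset Y^\vee$, and hence
$\#\Phi\le[Y^\vee:Y]=\operatorname{covol}(Y^\vee)^{-2}$. Minkowski's
theorem gives $|\xi|^2\le r\operatorname{covol}(Y^\vee)^{2/r}$, so
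$\#\Phi\le(rT(B))^r$.
\end{proof}

\begin{lemma}
\label{lemma:theta}
Suppose that $T=T(B)>0$. Let $n\ge2$ and $N=h^0(B,L^n)$. Let
$x_1,\dots,x_N\in B(\Kbar_v)$ satisfy $\dist(\tau(x_i),0)\le1/8$, and
let $s_1,\dots,s_N$ be sections of~$L^n$ with $\|s_j\|_{\sup}\le1$. Then
$$
  \|\det(s_j(x_i))\|_v\le|\varpi|_v^{NnT/384}.
$$
\end{lemma}
\begin{proof}
Let $\|s\|_{\sup}\le1$. By Theorem~\ref{theorem:uniformization}(c,d),
each Fourier term satisfies $\|s_u\|_v\le1$ everywhere on~$E$. Fix
$x\in E(\Kbar_v)$ with $s_u(x)\ne0$. As~$t$ runs over $\TT(\Kbar_v)$,
completing the square gives
$$
  \|s_u(tx)\|_v
  =|\varpi|_v^{\,\alpha+\frac n2|\trop(tx)+\beta+u^\sharp/n|^2},
$$
with~$\alpha$ independent of~$t$. The values $\trop(tx)$ are dense
in~$W$, so $\alpha\ge0$. Taking $t=1$ and applying the Cauchy--Schwarz
inequality, we find for all~$x$ that
\begin{equation}
  \label{equation:gaussian}
  \|s_u(x)\|_v\le
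  |\varpi|_v^{\frac{nT}{2}\,(\xi,\,\trop x+\beta+u^\sharp/n)^2}.
\end{equation}

For $a\in X/n\lambda Y$, let $\theta_a\in\RR/\ZZ$ be the class of
$(\xi,\beta+u^\sharp/n)$ for any $u\in a$. Call~$a$ \emph{far} if
$\dist(\theta_a,0)\ge1/4$, and \emph{near} otherwise. The map
$a\mapsto\theta_a-\theta_0$ is a homomorphism. It is nontrivial:
the vector~$\xi$ is primitive, so $(\xi,y)=1$ for some $y\in Y$,
and~$\lambda y$ is sent to~$1/n$. Thus the~$\theta_a$ are evenly
distributed over a coset of a cyclic group of some order $k\ge2$. At
least $\lfloor k/2\rfloor\ge k/3$ points of this coset lie in
$[1/4,3/4]$. The~$V_a$ all have the same dimension, so the sum of the
near~$V_a$ has dimension at most~$2N/3$.

Write $s_j=s_j'+s_j''$, where~$s_j'$ is the near part and~$s_j''$ the
far part. By~\eqref{equation:gaussian},
$$
  \|s_j'(x_i)\|_v\le1\qquad\text{and}\qquad
  \|s_j''(x_i)\|_v\le|\varpi|_v^{nT/128}.
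$$
Expand the determinant by multilinearity in the columns. A term with
more than~$2N/3$ near columns vanishes. Every other term has at
least~$N/3$ far columns, and the ultrametric inequality gives the result.
\end{proof}

\subsection{Small Points}

\begin{proposition}
\label{proposition:deep}
There is a constant $c_2\ge2$ with the following property. Suppose that
$T=T(B)\ge1$, and let $n\ge2$ be an integer with $nT\ge c_2H(B)$. Let
$\Gamma\subset B(K)$ be a nonempty finite set of points of height at
most~$T/c_2$. Then there is an abelian subvariety $B'\ne B$ with a
coset that contains at least
$$
  \frac{\deg B'}{8b\,n^{b-b'}\deg B}\cdot\#\Gamma
$$
points of~$\Gamma$.
\end{proposition}
\begin{proof}
Divide $\RR/\ZZ$ into~$8b$ equal arcs. There is a subset
$\Gamma_0\subset\Gamma$ with $\#\Gamma_0\ge\#\Gamma/(8b)$ that~$\tau$
maps into a single arc. Choose $x_0\in\Gamma_0$ and put
$\Sigma=\Gamma_0-x_0$. Every $x\in\Sigma(b)$ satisfies
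$$
  \dist(\tau(x),0)\le1/8\qquad\text{and}\qquad\hhat(x)\le4b^2T/c_2.
$$

Suppose that no nonzero section of~$L^n$ vanishes on~$\Sigma(b)$. Then
there are $x_1,\dots,x_N\in\Sigma(b)$ at which a basis of sections has
nonzero determinant. Lemma~\ref{lemma:theta} and
Proposition~\ref{proposition:determinant}, with $J=0$ and $\Lambda=1$,
give
$$
  \frac{\eta nT}{384}\le\frac{4b^2nT}{c_2}+c_1\bigl(H(B)+\log n\bigr).
$$
Now $H(B)\le nT/c_2$ and $\log n\le\sqrt{nT}\le nT/\sqrt{c_2}$. So this
inequality is false if~$c_2$ is large enough.

Therefore Lemma~\ref{lemma:zero} applies with $G=B$ and $M=L^n$. It
gives $B'\ne B$ such that~$\Gamma_0$ meets at most
$n^{b-b'}\deg B/\deg B'$ cosets of~$B'$. One of these cosets contains
the required number of points.
\end{proof}

\begin{corollary}
\label{corollary:deep}
Let~$T$ and~$n$ be as in Proposition~\ref{proposition:deep}, and let
$Q\in B(K)$ be a nontorsion point with
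$$
  \hhat(Q)\le\frac{T}{c_2\,(8b\,n^b\deg B)^2}.
$$
Then there are an abelian subvariety $B'\ne B$ and an integer $m'\ge1$
such that
$$
  m'Q\in B'\qquad\text{and}\qquad m'\deg B'\le16b\,n^{b-b'}\deg B.
$$
\end{corollary}
\begin{proof}
Let $S=8b\,n^b\deg B+1$ and $\Gamma=\{kQ:0\le k<S\}$. The coset given
by Proposition~\ref{proposition:deep} contains more than one point
of~$\Gamma$, so~$Q$ has finite order $m'<S$ modulo~$B'$. Hence that
coset contains at most $S/m'+1\le2S/m'$ points of~$\Gamma$. Comparing
this with the lower bound in the proposition gives the corollary.
\end{proof}

\section{The Case of Shallow Degeneration}
\label{section:shallow}
Here we prove a lower bound for points deep in the formal group, with
an exponent that does not depend on~$g$. The depth enters only through
the cost of moving a point there.

\subsection{Points on a $2$-adic Analytic Curve}
Let~$\DD$ be the open disc $|t|_v<2$ over~$K_v$.

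\begin{definition}
A point $Q\in B(K)$ is \emph{interpolable in~$B$} if there is a rigid
analytic map $\phi:\DD\to B$ with $\phi(k)=kQ$ for all $k\in\ZZ$, such
that $\phi^*L$ has an analytic section~$\epsilon$ with
$\|\epsilon(t)\|_v=1$ for all $t\in\DD(\Kbar_v)$.
\end{definition}

\begin{lemma}
\label{lemma:interpolable}
\leavevmode
\begin{enumerate}
\item[\upshape(a)]
There is a torsion-free subgroup $U\subset B(K)$ of index at most
$c\max\{1,T(B)\}^b$ whose points are all interpolable in~$B$.
\item[\upshape(b)]
If~$Q$ is interpolable in~$B$ and $mQ\in B'$, then~$mQ$ is interpolable
in~$B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a)
The special fiber of the N\'eron model has at most
$(\sqrt q+1)^{2b}\,\#\Phi$ rational points. Formal coordinates~$z$ at
the origin identify the kernel of reduction in~$B(K_v)$ with
$(\varpi O_v)^b$. The points with $z\in(4O_v)^b$ form a subgroup of
index at most~$4^{db}$ in this kernel. Let~$U$ be its intersection
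with~$B(K)$. Lemma~\ref{lemma:components} gives the bound for the index.

The formal logarithm and exponential are mutually inverse isometries of
the polydisc $|z|_v<1/2$. Thus~$U$ is torsion-free, and for $Q\in U$
the map $\phi(t)=\exp(t\log Q)$ is analytic on~$\DD$, with values in
the kernel of reduction. Extend~$L$ to a cubical line bundle on the
identity component of the N\'eron model, and choose a local generator
at the origin of the special fiber. It has canonical norm~$1$ on the
kernel of reduction, and we take~$\epsilon$ to be its pullback.

(b)
Replace $\phi(t)$ by $\phi(mt)$. The inverse image of~$B'$ is then a
closed analytic subset of~$\DD$ containing~$\ZZ$. A nonzero analytic
function on~$\DD$ has finitely many zeros in the closed unit disc, so
this inverse image is all of~$\DD$.
\end{proof}

\begin{lemma}
\label{lemma:schneider}
Let~$Q$ be interpolable in~$B$, and form the determinant~$\Delta$ of
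Section~\ref{section:determinants} with $x_i=k_iQ$. If $N\ge4$ and
$\|s_j\|_{\sup}\le1$ for all~$j$, then
$$
  \|\Delta(\bfs)\|_v\le2^{-R^2/4}\le|\varpi|_v^{R^2/4}.
$$
\end{lemma}
\begin{proof}
The function $f_j=\phi^*s_j/\epsilon^n$ is analytic and bounded by~$1$
on~$\DD$, so $f_j(t)=\sum_\mu a_{j\mu}t^\mu$ with
$|a_{j\mu}|_v\le2^{-\mu}$. For $l\le J$, the polynomial
$\binom tl t^\mu$ is integer valued of degree at most $\mu+J$. It is
therefore an integral combination of the $\binom t\nu$ with
$\nu\le\mu+J$. It follows that for integers $k\ge0$,
$$
  \binom klf_j(k)=\sum_{\nu=0}^{k}\binom k\nu b_{\nu,(l,j)},
  \qquad |b_{\nu,(l,j)}|_v\le2^{J-\nu},
$$
with coefficients independent of~$k$. By the Cauchy--Binet formula,
$\det\bigl(\binom{k_i}lf_j(k_i)\bigr)$ is an integral combination of
$R\times R$ minors of the matrix $(b_{\nu,(l,j)})$. Each minor
involves~$R$ distinct values of~$\nu$, so its absolute value is at most
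$2^{RJ-R(R-1)/2}$. Finally,
$$
  \frac{R-1}2-J\ge\frac R2-\frac RN\ge\frac R4.
$$
\end{proof}

\subsection{The Height of an Interpolable Point}

\begin{proposition}
\label{proposition:shallow}
If $Q\in B(K)$ is a nontorsion point that is interpolable in~$B$, then
$$
  \hhat(Q)\ge\frac1{c_3\,H(B)\,(\deg B)^2}.
$$
\end{proposition}
\begin{proof}
We use induction on~$b$, allowing the constant to grow at each of the
at most~$g$ steps. Fix an integer $n\ge4$, depending only on~$g$
and~$d$, such that
\begin{equation}
  \label{equation:choiceofn}
  2+\log\bigl((g+2)!\,y\bigr)+c_1(1+\log y)\le\eta y/8
  \qquad\text{for all $y\ge n$.}
\end{equation}
Put $J=\lceil H(B)\rceil$, and let $N=n^b\deg B/b!\ge n$ and $R=(J+1)N$
as before. Let $G=\GG_a\times B$ and $M=\mathcal O(J)\boxtimes L^n$,
and put
$$
  S=\deg_MG=(b+1)Jn^b\deg B,\qquad
  \Sigma=\{(k,kQ):0\le k\le S\}.
$$
The points $(k,kQ)$ of $\Sigma(b+1)$ satisfy $0\le k\le S'$, where
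$S'=(g+2)!\,JN$.

Suppose first that no nonzero section of~$M$ vanishes on $\Sigma(b+1)$.
The products of the $\binom tl$, $0\le l\le J$, with a basis of
$H^0(B,L^n)$ form a basis of the sections of~$M$. So there are
$k_1,\dots,k_R\le S'$ for which~$\Delta$ is nonzero, with $x_i=k_iQ$.
We may take $\Lambda=(eS'/J)^J$, and Lemma~\ref{lemma:schneider} allows
$\gamma=R/4$. Since $H(B)\le J$ and $n\le N$,
Proposition~\ref{proposition:determinant}
and~\eqref{equation:choiceofn} give
\begin{align*}
  \frac{\eta JN}4
  &\le nS'^2\hhat(Q)
     +J\Bigl(2+\log\bigl((g+2)!\,N\bigr)+c_1(1+\log N)\Bigr)\\
  &\le nS'^2\hhat(Q)+\frac{\eta JN}8.
\end{align*}
Hence $\hhat(Q)\ge1/(cJN)\ge1/(cH(B)\deg B)$, which suffices.

Otherwise Lemma~\ref{lemma:zero} provides a connected subgroup
$G'\ne G$. The image of~$\Sigma$ in~$G/G'$ has at most~$S$ elements,
while $\#\Sigma=S+1$. The connected subgroups of~$G$ have the form
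$0\times B'$ or $\GG_a\times B'$, and~$\Sigma$ injects modulo those of
the first kind. Thus $G'=\GG_a\times B'$ with $B'\ne B$, the point~$Q$
has finite order~$m'$ modulo~$B'$, and the image of~$\Sigma$ has
exactly~$m'$ elements. As $\deg_MG'\ge J\deg B'$, the lemma gives
$$
  m'\deg B'\le(b+1)n^b\deg B\le c\deg B.
$$
The point~$m'Q$ is nontorsion, so $B'\ne0$; in particular this case
does not arise when $b=1$. By Lemma~\ref{lemma:interpolable}(b), the
point~$m'Q$ is interpolable in~$B'$, and by
Lemma~\ref{lemma:subvariety} we have $H(B')\le cH(B)$. The induction
hypothesis yields
$$
  \hhat(Q)=\frac{\hhat(m'Q)}{m'^2}
  \ge\frac1{cH(B')(m'\deg B')^2}\ge\frac1{cH(B)(\deg B)^2}.
$$
\end{proof}

\begin{corollary}
\label{corollary:shallow}
Every nontorsion point $Q\in B(K)$ satisfies
$$
  \hhat(Q)\ge\frac1{c\,\max\{1,T(B)\}^{2b}\,H(B)\,(\deg B)^2}.
$$
\end{corollary}
\begin{proof}
Multiply~$Q$ by the index of the group~$U$ of
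Lemma~\ref{lemma:interpolable}(a), and apply
Proposition~\ref{proposition:shallow}.
\end{proof}

\section{Proof of the Main Theorem}
\label{section:proof}
Corollary~\ref{corollary:deep} may produce a smaller abelian subvariety
instead of a height bound. As is usual in transcendence theory, we rule
this out by starting from a subvariety that is extremal for a suitable
weight. The next lemma fixes the weight.

\begin{lemma}
\label{lemma:parameters}
There are an integer $n\ge2$ and a real number~$\omega$ with
$$
  16gn<\omega\le c\sqrt H
$$
such that every $B\subset A$ with $\deg B\le\omega^g\deg A$ satisfies
$$
  H(B)\le cH\qquad\text{and}\qquad n\sqrt H\ge c_2H(B).
$$
\end{lemma}
\begin{proof}
Put $\omega=C\sqrt H$ with $C\ge3$. If $\deg B\le\omega^g\deg A$, then
Lemma~\ref{lemma:subvariety} gives $H(B)\le c_4H\log C$, with $c_4\ge1$
independent of~$C$. Take $n=\lceil c_2c_4\sqrt H\log C\rceil$, and
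choose~$C$, depending only on~$g$ and~$d$, so that
$C>32g\,c_2c_4\log C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
(a)
Let~$n$ and~$\omega$ be as in Lemma~\ref{lemma:parameters}. Among all
pairs $(B,m)$ with $B\subset A$, $m\ge1$ and $mP\in B$, choose one that
minimizes $m\,\omega^b\deg B$. A minimum exists because $m\deg B$ is a
positive integer and~$b$ takes finitely many values. We have $B\ne0$,
since~$P$ is nontorsion. Comparison with $(A,1)$ shows that
\begin{equation}
  \label{equation:minimal}
  m\,\omega^b\deg B\le\omega^g\deg A,
\end{equation}
so Lemma~\ref{lemma:parameters} applies to~$B$. Let $Q=mP$ and $T=T(B)$.

Suppose that $T\ge\sqrt H$. Then $T\ge1$ and $nT\ge c_2H(B)$. If the
conclusion of Corollary~\ref{corollary:deep} held for~$Q$, then we would
have $mm'P\in B'$ and
$$
  m'\deg B'\le(16gn)^{b-b'}\deg B<\omega^{b-b'}\deg B.
$$
The pair $(B',mm')$ would then contradict the choice of $(B,m)$. So the
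height hypothesis of that corollary fails, and~\eqref{equation:minimal}
gives
$$
  \hhat(P)>\frac{T}{c_2\,(8b\,m\,n^b\deg B)^2}
  \ge\frac1{c_2\,(8g\,\omega^g\deg A)^2}
  \ge\frac1{c\,(\deg A)^2H^g}.
$$

Suppose instead that $T<\sqrt H$. By~\eqref{equation:minimal} we have
$m\deg B\le cH^{(g-b)/2}\deg A$, and
Corollary~\ref{corollary:shallow} gives
$$
  \hhat(P)\ge\frac1{c\,H^{b+1}(m\deg B)^2}
  \ge\frac1{c\,(\deg A)^2H^{g+1}}.
$$
This proves~(a).

(b)
Now no positive multiple of~$P$ lies in a proper abelian subvariety, so
we work on~$A$ itself. Let $T=T(A)$ and $a=(2g-1)/(4g+1)$. If
$T\ge H^a$, apply Corollary~\ref{corollary:deep} with
$n=\lceil c_2H^{1-a}\rceil$. Its conclusion is impossible, so
$$
  \hhat(P)\ge\frac1{c\,(\deg A)^2H^{2g(1-a)-a}}.
$$
If $T<H^a$, then Corollary~\ref{corollary:shallow} gives
$$
  \hhat(P)\ge\frac1{c\,(\deg A)^2H^{2ga+1}}.
$$
Both exponents are equal to $g+\frac{g+1}{4g+1}$.
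\end{proof}

\section{Application to Torsion Points}
\label{section:torsion}
The same dichotomy bounds the torsion subgroup. The shallow case is now
immediate, since the group~$U$ has no torsion.

\begin{proof}[Proof of Theorem~\ref{theorem:torsion}]
Let $\Gamma=A(K)_\tors$, and let~$n$ and~$\omega$ be as in
Lemma~\ref{lemma:parameters}. Choose an abelian subvariety
$B\subset A$, this time allowing $B=0$, that minimizes
$[\Gamma:\Gamma\cap B]\,\omega^b\deg B$. Comparison with~$A$ gives
\begin{equation}
  \label{equation:minimaltorsion}
  [\Gamma:\Gamma\cap B]\,\omega^b\deg B\le\omega^g\deg A.
\end{equation}
If $B=0$, this is the desired bound, so assume that $B\ne0$.

Suppose that $T(B)\ge\sqrt H$. Then
Proposition~\ref{proposition:deep} applies to the finite group
$\Gamma\cap B$, whose points have height zero. A coset of~$B'$ contains
at most $\#(\Gamma\cap B')$ points of this group, so we obtain
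$B'\ne B$ with
$$
  [\Gamma\cap B:\Gamma\cap B']\deg B'
  \le8b\,n^{b-b'}\deg B<\omega^{b-b'}\deg B.
$$
This contradicts the choice of~$B$.

Hence $T(B)<\sqrt H$. By Lemma~\ref{lemma:interpolable}(a), the group
$\Gamma\cap B$ injects into $B(K)/U$, which has order at
most~$cH^{b/2}$. Together with~\eqref{equation:minimaltorsion}, this
gives
$$
  \#\Gamma\le cH^{b/2}\,\omega^{g-b}\deg A\le c\,(\deg A)\,H^{g/2}.
$$
\end{proof}

\end{document}
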